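\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\CC{\mathbb C}\def\ZZ{\mathbb Z}\def\EE{\mathbb E}
\def\Uq{U_q(\widehat{\mathfrak g})}
\def\M{\mathcal M}\def\V{\mathcal V}\def\E{\mathcal E}
\def\PP{\mathcal P}\def\R{\mathcal R}
\def\sM{\mathscr M}\def\sV{\mathscr V}
\def\ev{\operatorname{ev}}
\def\<{\langle}\def\>{\rangle}

\title{Weight Functions and Monodromy of the Quantum\\ Knizhnik--Zamolodchikov Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the quantum Knizhnik--Zamolodchikov equations, at generic step and twist, for every untwisted quantum affine algebra and arbitrary irreducible modules of category $\mathcal O$, in particular for all finite-dimensional irreducible modules. Every solution is a $q$-hypergeometric integral of a projection of Drinfeld currents against an elliptic weight function. We construct these elliptic functions and the dynamical $R$-matrices which permute them. We prove that, up to a gauge transformation, these $R$-matrices are the connection matrices of the equations. This gives the elliptic analog of the Kohno--Drinfeld theorem, conjectured by Frenkel and Reshetikhin, for all simple Lie algebras.
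\end{abstract}

\section{Introduction}

Off-shell Bethe vectors, also called weight functions, serve two purposes. At solutions of the Bethe equations they give eigenvectors of transfer matrices. Integrated over their parameters, they are expected to solve the quantum Knizhnik--Zamolodchikov (qKZ) equations \cite{FR}. For the differential KZ equations the corresponding theory exists for every simple Lie algebra $\mathfrak g$: there are solutions in hypergeometric integrals \cite{SV}, and by the Kohno--Drinfeld theorem the monodromy is given by the $R$-matrices of $U_q(\mathfrak g)$. Frenkel and Reshetikhin conjectured that, in the same way, the connection matrices of the qKZ equations for $\Uq$ are $R$-matrices of an elliptic quantum group (see \cite{FR} and the introduction to \cite{M}).

Tarasov and Varchenko found Jackson integral solutions for $\mathfrak{gl}_N$ \cite{TV1}. For $\mathfrak{sl}_2$ they carried out the whole program, with integral formulas, completeness and elliptic monodromy \cite{TV2}. Connection matrices were later identified in type $A$ \cite{M,EM} and for the vector representations of the classical series \cite{K}. The most general results known to us are due to Aganagic and Okounkov \cite{AO1,AO2}, see also \cite{AFO,O2}. They use quiver varieties, and among simple Lie algebras they cover the simply laced ones, with tensor products of fundamental modules. For arbitrary $\mathfrak g$, the abelian part of the additive equations was treated in \cite{GTL}. One may also define an elliptic quantum group by twisting $\Uq$ with a solution of the qKZ equation \cite{JKOS}. Its $R$-matrix is then an infinite product of operators, and the problem is to compute it.

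A weight function for every $\mathfrak g$ was constructed in \cite{EKhP} as a projection of a product of Drinfeld currents. It is a formal series with good comultiplication properties. In \cite{KP2} such projections for $\mathfrak{gl}_N$ were collected into generating series which are invertible with respect to a $\star$-product. The goal of this paper is to obtain from these series the integral solutions and the monodromy of the qKZ equations for every $\mathfrak g$ and arbitrary irreducible modules. The main result is Theorem~\ref{main}.

The basic object is a module of rational functions generated by products attached to the orderings of the variables. Inversion of generating series shows that the components of the weight function are exactly the symmetric elements of this module which obey certain growth conditions. The same module exists over an elliptic curve. There the growth conditions are replaced by a cohomology vanishing theorem, which produces an \emph{elliptic weight function} for every irreducible module. Changing the order in a product of these functions defines elliptic dynamical $R$-matrices. Their definition involves only an interpolation problem for theta functions. We then pair the two modules by an integral, prove that the pairing is nondegenerate, and show that ordered products of elliptic weight functions give the asymptotic solutions.

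The scheme of pairing trigonometric with elliptic weight functions is that of \cite{TV2}. Shuffle algebras come from \cite{FO,E}. Induction on degrees in subsets of variables, and the description of modules as quotients of shuffle algebras, were developed by Negu\c t \cite{N1,N2}. The use of acyclic line bundles of degree zero follows the construction of elliptic stable envelopes in \cite{O1,O2}.

We assume throughout the nonresonance conditions \eqref{nonres}, which exclude in particular rational levels. The elliptic $R$-matrices are taken in the shuffle realization (see Remark~\ref{currents}), and we do not compare it with other presentations of elliptic quantum groups. The gauge transformation is built from integrals attached to single modules. It does not depend on the spectral parameters, and we prove that it is invertible without evaluating it in general. The last subsection works out the simplest example. Our conventions for $\Uq$ are in the Appendix.

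\section{Generating series and $\star$-product}

\subsection{Shuffle modules}

Let $\alpha_i$ be the simple roots of $\mathfrak g$, let $Q$ be the root lattice and $Q_+$ its positive cone. Short roots have square length $2$. Fix $q\in\CC^*$, not a root of unity, and a value of $\log q$. A \emph{highest weight} is a collection of rational functions $\Lambda_i(t)$, regular at $0$ and $\infty$, such that
\[
\Lambda_i(\infty)=\Lambda_i(0)^{-1}=q^{(\lambda,\alpha_i)}
\]
for some complex weight $\lambda$. Fix highest weights $\Lambda^1,\dots,\Lambda^n$ with weights $\lambda_1,\dots,\lambda_n$, and put $\lambda=\sum\lambda_k$. Let $\Gamma\subset\CC^*$ be the group generated by $q$, the numbers $\Lambda^k_i(\infty)$, and the zeros and poles of all $\Lambda_i^k$. Take $z_1,\dots,z_n\in\CC^*$ with $z_k/z_l\notin\Gamma$ for $k\ne l$, and put $\Sigma=\bigcup_k z_k\Gamma$.

Let $A$ be a finite set of variables. Each variable $t$ has a type $i(t)$, and we write $\alpha_t=\alpha_{i(t)}$. The \emph{weight} of $A$ is $\beta_A=\sum_{t\in A}\alpha_t$. A function is \emph{symmetric} if it is invariant under the group $S_A$ of type-preserving permutations. The elements of $\hat A=A\cup\{z_1,\dots,z_n\}$ are called \emph{letters}. For distinct letters we put
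\begin{equation}\label{zeta}
\zeta(t,t')=\frac{1-q^{-(\alpha_t,\alpha_{t'})}t'/t}{1-t'/t},\qquad
\zeta(z_k,t)=\Lambda^k_{i(t)}(t/z_k),\qquad \zeta(t,z_k)=\zeta(z_l,z_k)=1 .
\end{equation}
Each $\zeta(x,y)$ is a rational function of $y/x$ whose zeros, poles and values at $0,\infty$ lie in $\Gamma$. For a linear order $\sigma$ on a set of letters, and for disjoint sets of letters $B,C$, put
\[
Z_\sigma=\prod_{x\prec y}\zeta(x,y),\qquad Z_{B,C}=\prod_{x\in B,\ y\in C}\zeta(x,y).
\]
Let $\M(B)$ be the module, over Laurent polynomials in the variables of $B$, generated by the $Z_\sigma$ for all orders on $B$. Let $\M^r(B)$ be the submodule generated by the orders which begin with at least $r$ variables. Put $\V(B)=\M(B)/\M^1(B)$. For a decomposition $A=A_1\sqcup\dots\sqcup A_n$ we always write $B_k=A_k\cup\{z_k\}$.

\begin{lemma}\label{local}
{\rm(i)} The module $\V(\hat A)$ is finite-dimensional and supported in $\Sigma^A$. There is an $S_A$-equivariant isomorphism
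\begin{equation}\label{fact}
\V(\hat A)\cong\bigoplus_{A=A_1\sqcup\dots\sqcup A_n}\V(B_1)\otimes\dots\otimes\V(B_n),
\end{equation}
in which a summand collects the points with $t\in z_k\Gamma$ for $t\in A_k$.

{\rm(ii)} The modules $\M(\hat A)$ and $\M^1(\hat A)$ do not change if $z_1,\dots,z_n$ are replaced by one letter, equal to $1$, with highest weight $\prod_k\Lambda^k(t/z_k)$.
\end{lemma}

\begin{proof}
We work locally at a point of $(\CC^*)^A$. Join two letters $x,y$ if $\zeta(x,y)$ or $\zeta(y,x)$ has a zero or a pole at this point, and call the connected components \emph{clusters}. Ratios of letters of a cluster lie in $\Gamma$, so a cluster contains at most one $z_k$. Up to a unit of the local ring, $Z_\sigma$ depends only on the restrictions of $\sigma$ to the clusters.

Without changing these restrictions, we can put first the clusters which contain no $z_k$, and interlace the others so that $z_1,\dots,z_n$ become neighbours. An order which began with a variable still does so. This proves (ii). It also shows that $\V(\hat A)$ vanishes at the point unless every cluster contains some $z_k$. There are finitely many such points, and they lie in $\Sigma^A$.

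Suppose that $t\in z_k\Gamma$ for $t\in A_k$. Then $\M(\hat A)$ is locally generated by the products $Z_{\sigma_1}\cdots Z_{\sigma_n}$, where $\sigma_k$ is an order on $B_k$. The submodule $\M^1(\hat A)$ is generated by the products in which some $\sigma_k$ begins with a variable. This gives \eqref{fact}.
\end{proof}

Let now $n=1$ and $z_1=1$. Multiply all variables of a nonempty subset $J\subset A$ by a parameter $s$. We call $f\in\M(\hat A)$ \emph{reduced} if, for every such $J$ and generic values of the variables,
\begin{equation}\label{red}
f=O(s^{-1})\quad (s\to\infty),\qquad f=O(1)\quad (s\to0).
\end{equation}

\begin{lemma}\label{window}
A reduced element of $\M^1(\hat A)$ is zero.
\end{lemma}

\begin{proof}
Let $f\in\M^r(\hat A)$ be reduced, $r\ge1$. It suffices to show that $f\in\M^{r+1}(\hat A)$. Write
\[
f=\sum_{|J|=r}f_JZ_{J,K},\qquad K=A\setminus J,\qquad f_J\in\M(J)\otimes\M(\hat K).
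\]
We claim that the image $\bar f_J$ of $f_J$ in $\M(J)\otimes\V(\hat K)$ vanishes.

Fix $J$ and put $N=\prod_{t\in J,\,t'\in K}(t-t')$. Each $NZ_\sigma$ lies in $\CC(J)\otimes\M(\hat K)$, where $\CC(J)$ is the field of rational functions of $J$. It lies in $\CC(J)\otimes\M^1(\hat K)$ if a variable of $K$ precedes $z_1$. Hence the terms with $J'\neq J$ drop out, and the image of $Nf$ in $\CC(J)\otimes\V(\hat K)$ is
\begin{equation}\label{img}
\prod_{t\in J,\,t'\in K}\big(t-q^{-(\alpha_t,\alpha_{t'})}t'\big)\cdot\bar f_J .
\end{equation}
Scale $J$ by $s$. The function $Nf$ is $O(s^{|J||K|-1})$ at infinity and $O(1)$ at zero. So are its coefficients in a basis of $\M(\hat K)$, and therefore so is \eqref{img}. The product in \eqref{img} acts on the finite-dimensional space $\V(\hat K)$ as a polynomial in $s$ of degree $|J||K|$ with invertible highest and constant coefficients. Thus $\bar f_J$ satisfies \eqref{red}. It is a Laurent polynomial in $s$, so it vanishes.
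\end{proof}

\subsection{Generating series}

The \emph{shuffle product} of symmetric rational functions is
\[
(f\star f')(A)=\sum_{A=J\sqcup K}f(J)f'(K)Z_{J,K},
\]
where $J$ and $K$ have the weights of $f$ and $f'$. Let $\mathcal S$ be the algebra generated under this product by Laurent monomials in one variable. Averaging over $S_A$ shows that its part of weight $\beta_A$ is $\M(A)^{S_A}$.

We need a formal version of this product, as in \cite{KP2}. A \emph{generating series} $\mathcal A$ is a collection of formal series $\mathcal A(t_1,\dots,t_m)$ in $t_1^{\pm1},\dots,t_m^{\pm1}$ with coefficients in an algebra, one for each sequence of types, $m\ge0$. Put
\begin{equation}\label{star}
(\mathcal A\star\mathcal B)(A)=\sum_{A=J\sqcup K}\mathcal A(J)\mathcal B(K)\,\gamma_{J,K},\qquad
\gamma_{J,K}=\prod_{\substack{a<b\\ t_a\in K,\ t_b\in J}}\frac{\zeta(t_b,t_a)}{\zeta(t_a,t_b)} .
\end{equation}
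Here $A=(t_1,\dots,t_m)$, subsets inherit the order, and $\gamma_{J,K}$ is expanded in powers of $t_b/t_a$.

We call a series \emph{positive} if in each of its terms the degree in $t_1,\dots,t_a$ is bounded above for every $a$. We call it \emph{negative} if the degree in $t_a,\dots,t_m$ is bounded below for every $a$. Each of these classes is an associative algebra, in which a series with free term $1$ is invertible. Consider a product in which one factor is arbitrary, those to its left are negative, and those to its right are positive. Only finitely many terms of the factors $\gamma$ contribute to a given monomial. So such products are also defined and associative.

Let $f$ be a symmetric rational function whose denominator is a product of binomials $t-ct'$ and $t-c$. Denote by $f^+$ and $f^-$ the expansions of $f/\prod_{a<b}\zeta(t_a,t_b)$ in the domains
\[
|t_1|\gg\dots\gg|t_m|\gg1\qquad\text{and}\qquad 1\gg|t_1|\gg\dots\gg|t_m| .
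\]
They are a positive and a negative series. The maps $f\mapsto f^\pm$ are injective and respect the $\star$-products. For $f\in\mathcal S$ we have $f^+=f^-$, and we identify this series with $f$.

\section{Weight functions for $\Uq$}

\subsection{Projections of products of currents}

Let $V$ be the irreducible $\Uq$-module with highest weight $\Lambda$. It is generated by a vector $v$ with $E_i(t)v=0$ and $\psi_i^\pm(t)v=\Lambda_i(t)v$. Its subspaces $V[\beta]$ of weight $\lambda-\beta$, $\beta\in Q_+$, are finite-dimensional. These are the irreducible modules of category $\mathcal O$ \cite{MY}, and they include all finite-dimensional irreducible modules. We write $V^*=\bigoplus V[\beta]^*$.

Let $P^\pm$ be the projections recalled in the Appendix. Define the generating series
\[
\mathcal F(t_1,\dots,t_m)=F_{i(t_1)}(t_1)\cdots F_{i(t_m)}(t_m),\qquad \PP^\pm=P^\pm(\mathcal F).
\]
We use two results of \cite{EKhP}, valid for every $\mathfrak g$. They are written out for $\mathfrak{sl}_3$ in \cite[Sections 2.4 and 3.1]{KP1}. The first is the ordered decomposition \eqref{dec}. Applied to a product of currents, as in \cite[Section 3.1]{KP2}, it reads
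\begin{equation}\label{order}
\mathcal F=\PP^-\star\PP^+ .
\end{equation}
The second is the comultiplication rule. If $v_1,v_2$ are highest vectors with highest weights $\Lambda^1,\Lambda^2$, then $v_1\otimes v_2$ is a highest vector with highest weight $\Lambda^1\Lambda^2$, and
\begin{equation}\label{copr}
\PP^+(A)(v_1\otimes v_2)=\sum_{A=J\sqcup K}\PP^+(J)v_1\otimes\PP^+(K)v_2\ \gamma_{J,K}\prod_{t\in K}\Lambda^1_{i(t)}(t).
\end{equation}

The projections preserve the weight and the loop degree. A nonempty product $F_{i_1}[r_1]\cdots F_{i_a}[r_a]$ is therefore killed by $P^+$ if $\sum r_j\le0$, and by $P^-$ if $\sum r_j>0$. The kernel of $P^+$ is a right ideal and the kernel of $P^-$ is a left ideal. Hence, for $1\le a\le m$,
\begin{equation}\label{supp}
\begin{aligned}
&\text{the monomials of $\PP^+(t_1,\dots,t_m)$ have degree $<0$ in $t_1,\dots,t_a$;}\\
&\text{the monomials of $\PP^-(t_1,\dots,t_m)$ have degree $\ge0$ in $t_a,\dots,t_m$.}
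\end{aligned}
\end{equation}
The second property is preserved by \eqref{star}, so it also holds for $(\PP^-)^{-1}$.

\subsection{Inverting the generating series}

\begin{proposition}\label{wf}
Let $n=1$, $z_1=1$, $\beta=\beta_A$. There is a symmetric rational function $w_V(A)$ with values in $V[\beta]$ such that $w_V^+=\PP^+v$ and $w_V^-=(\PP^-)^{-1}v$. The map $\xi\mapsto\xi(w_V)$ is an isomorphism of $V[\beta]^*$ onto the space of reduced symmetric elements of $\M(\hat A)$. This space projects isomorphically onto $\V(\hat A)^{S_A}$.
\end{proposition}

We call $w_V$ the \emph{weight function} of $V$.

\begin{proof}
Fix $i,r$ and put $e=(q_i-q_i^{-1})E_i[r]$. Let $\mathcal X^\pm$ be the series with two nonzero terms: the free term $e$, and $t^r\psi_i^\pm(t)$ for one variable of type $i$. Compute $[e,\mathcal F]$ by \eqref{EF}, and use \eqref{psiF} to move $\psi^+$ to the right and $\psi^-$ to the left. The result is $\mathcal X^-\star\mathcal F=\mathcal F\star\mathcal X^+$. By \eqref{order},
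\begin{equation}\label{Y}
\mathcal Y:=(\PP^-)^{-1}\star\mathcal X^-\star\PP^-=\PP^+\star\mathcal X^+\star(\PP^+)^{-1}.
\end{equation}
The series $\mathcal Y$ is both positive and negative. So its part of any given weight has finitely many components homogeneous in the variables.

\emph{Step 1.} Call a series \emph{good} if the matrix elements in $V$ of its homogeneous components lie in $\mathcal S$. A product of good positive series is good, and likewise for negative series. The series $\mathcal X^\pm$ are good. We show by induction that the parts $\PP^\pm_\beta$ of weight $\beta\neq0$ are good.

By the induction hypothesis, the part of weight $\beta$ of \eqref{Y} gives $[e,\PP^-_\beta]\equiv-[e,\PP^+_\beta]$ modulo good series. By \eqref{supp} the two sides have no total degree in common, so both are good. Take a linear functional on scalar series of weight $\beta$ and fixed degree which vanishes on $\mathcal S$, and apply it to the matrix elements of $\PP^\pm_\beta$. We get an operator $x$ of weight $-\beta$ which commutes with all $E_i[r]$. Suppose $xu\ne0$ for a weight vector $u$. By irreducibility, $yxu$ is a nonzero multiple of $v$ for some product $y$ of the $E_i[r]$. But $yxu=xyu$, and $yu=0$ because it has weight $\lambda+\beta$. Thus $x=0$, and $\PP_\beta^\pm$ is good. It follows that in each weight the matrix elements of $\mathcal Y$ lie in $\mathcal S$.

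\emph{Step 2.} Put $\mathbf w^+=\PP^+v$ and $\mathbf w^-=(\PP^-)^{-1}v$. By \eqref{Y} we have $\mathcal Y\star\mathbf w^\pm=\mathbf w^\pm\star(t^r\Lambda_i(t))^\pm$. The free term of $\mathcal Y$ is $e$. So for $\xi\in V[\beta-\alpha_i]^*$,
\begin{equation}\label{action}
(\xi\circ e)(\mathbf w^\pm)=\xi(\mathbf w^\pm)\star\big(t^r\Lambda_i(t)\big)^\pm-\sum_jy_j\star\xi_j(\mathbf w^\pm).
\end{equation}
The sum is finite, the $y_j\in\mathcal S$ have nonzero weights, and $y_j$, $\xi_j$ are the same for both signs. For $\beta\ne0$ the functionals $\xi\circ e$ span $V[\beta]^*$, since $V$ is irreducible. By induction, $\mathbf w^+$ and $\mathbf w^-$ are the expansions of one function $w_V$ with components in $\M(\hat A)^{S_A}$.

The sum in \eqref{action} lies in $\M^1(\hat A)$, and right multiplication by $t^r\Lambda_i$ preserves the submodules $\M^1$. Hence every product $t^{r_1}\Lambda_{i_1}\star\dots\star t^{r_m}\Lambda_{i_m}$ is congruent to a component of $w_V$. These products span $\V(\hat A)^{S_A}$. So $V[\beta]^*\to\V(\hat A)^{S_A}$ is surjective.

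\emph{Step 3.} Any subset of $A$ can be listed first or last. Thus \eqref{supp}, applied to the two expansions, shows that the components of $w_V$ are reduced.

On the finite-dimensional span of the operators $F_i[r]$ between two weight spaces, commutators with $h_i[\pm1]$ give mutually inverse shifts of $r$. So the modes with $r>0$ have the same span, and their products generate $V$ from $v$. These products are fixed by $P^+$. Therefore the coefficients of $\mathbf w^+$ span $V$, and $\xi\mapsto\xi(w_V)$ is injective. Lemma~\ref{window} and Step~2 complete the proof.
\end{proof}

\subsection{Tensor products and the qKZ equations}

Let $V_k$ be irreducible with highest weight $\Lambda^k$, and let $V_k(z_k)$ be its twist with highest weight $\Lambda^k(t/z_k)$. From now on $V=V_1\otimes\dots\otimes V_n$. We call $V_1[\beta_1]\otimes\dots\otimes V_n[\beta_n]$ and its dual \emph{blocks}, and put $\mu_k=\lambda_k-\beta_k$. A function of the $\beta_k$ is regarded as a block diagonal operator.

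For an order $\pi$ on $\{1,\dots,n\}$ put
\begin{equation}\label{wpi}
w_\pi(A;z)=\sum_{A=A_1\sqcup\dots\sqcup A_n}w_{V_1}(A_1/z_1)\otimes\dots\otimes w_{V_n}(A_n/z_n)\prod_{k\prec l}Z_{B_k,B_l}.
\end{equation}
Its components lie in $\M(\hat A)$. For the standard order we write $w$. By \eqref{copr}, $w_\pi^+$ is the result of applying $\PP^+$ to the highest vector of the product of the $V_k(z_k)$ taken in the order $\pi$.

This product has the irreducible subquotient $L$ with highest weight $\prod_k\Lambda^k(t/z_k)$. Proposition~\ref{wf} and Lemma~\ref{local} give
\begin{equation}\label{dim}
\dim L[\beta]=\dim\V(\hat A)^{S_A}=\dim V[\beta].
\end{equation}
So the product is isomorphic to $L$ in every order. Let $R_{kl}(z_k/z_l)\in\operatorname{End}(V_k\otimes V_l)$ be the isomorphism $V_k(z_k)\otimes V_l(z_l)\to V_l(z_l)\otimes V_k(z_k)$ preserving highest vectors, followed by the flip. If $\pi'$ is obtained from $\pi$ by exchanging neighbours $k\prec l$, then
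\begin{equation}\label{Rw}
R_{kl}(z_k/z_l)\,w_\pi=w_{\pi'} .
\end{equation}
The components of $w_\pi$ are linearly independent. By Cramer's rule, $R_{kl}$ is a rational function, regular and invertible outside $\Gamma$.

Fix a step $p$ with $0<|p|<1$ and a twist $\kappa$, that is, a character $\beta\mapsto\kappa^\beta$ of $Q$. Let $z^{(k)}$ be the point $z$ with $z_k$ replaced by $pz_k$. The \emph{qKZ equations} for a $V$-valued function are
\begin{gather}\label{qkz}
\Psi(z^{(k)})=\mathsf K_k(z)\Psi(z),\qquad k=1,\dots,n,\\
\mathsf K_k(z)=R_{k,k-1}\Big(\frac{pz_k}{z_{k-1}}\Big)\cdots R_{k,1}\Big(\frac{pz_k}{z_1}\Big)\ \kappa^{\beta_k}\
R_{k,n}\Big(\frac{z_k}{z_n}\Big)\cdots R_{k,k+1}\Big(\frac{z_k}{z_{k+1}}\Big).\nonumber
\end{gather}
As in \cite{TV2}, we have removed the scalar factors of the universal $R$-matrix. Solutions are functions of the $\log z_k$, and a value of $\log p$ is fixed.

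\section{Elliptic weight functions and $R$-matrices}

\subsection{An interpolation problem}

In the rest of the paper we assume
\begin{equation}\label{nonres}
p^r\notin\Gamma\quad(r\ge1),\qquad \kappa^\gamma\notin\Gamma p^\ZZ\quad(0\ne\gamma\in Q).
\end{equation}
We call $z$ \emph{generic} if $z_k/z_l\notin\Gamma p^\ZZ$ for $k\ne l$. Unless stated otherwise, $z$ is generic. Since $\Gamma$ is countable, these conditions remove countably many hypersurfaces.

Put $(u)_\infty=\prod_{r\ge0}(1-p^ru)$ and $\theta(u)=(u)_\infty(p/u)_\infty$. Write
\begin{equation}\label{ab}
\zeta(x,y)=c\prod_j\frac{1-a_jy/x}{1-b_jy/x},\qquad
\varphi(x,y)=\prod_j\frac{(a_jy/x)_\infty}{(b_jy/x)_\infty},\qquad
\vartheta(x,y)=\prod_j\frac{\theta(a_jy/x)}{\theta(b_jy/x)},
\end{equation}
with $a_j,b_j,c\in\Gamma$. Under $y\mapsto py$ the function $\vartheta(x,y)$ is multiplied by $\prod b_j/a_j$. This constant is $q^{(\alpha_t,\alpha_{t'})}$ for the pair $(t,t')$ and $q^{-2(\lambda_k,\alpha_t)}$ for the pair $(z_k,t)$. Define $\Theta_\sigma$ and $\Theta_{B,C}$ like $Z_\sigma$ and $Z_{B,C}$, with $\vartheta$ in place of $\zeta$.

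For $\beta=\beta_A$, let $\E_\beta(z)$ be the space of symmetric functions $W$ such that
\begin{equation}\label{E}
W=\sum_\tau h_\tau\Theta_\tau,\qquad W\big|_{t\mapsto pt}=\kappa^{\alpha_t}q^{-(\lambda,\alpha_t)}\,W\quad(t\in A).
\end{equation}
Here $\tau$ runs over the orders on $\hat A$, and the $h_\tau$ are holomorphic on $(\CC^*)^A$. Note that $\E_\beta(z^{(k)})=\E_\beta(z)$.

At a point of $\Sigma^A$ each ratio $\Theta_\tau/Z_\tau$ is holomorphic and nonzero. So the germs of $W$ at these points define a class $\ev W\in\V(\hat A)^{S_A}$.

\begin{proposition}\label{interp}
The map $\ev:\E_\beta(z)\to\V(\hat A)^{S_A}$ is an isomorphism. In particular, $\dim\E_\beta(z)=\dim V[\beta]$.
\end{proposition}

\begin{proof}
Let $\EE=\CC^*/p^\ZZ$. Define a coherent sheaf $\sM^r(\hat A)$ on $\EE^A$ as follows. Its sections have the multipliers \eqref{E}, and locally they are holomorphic combinations of those $\Theta_\tau$ for which $\tau$ begins with at least $r$ variables. Put $\sM=\sM^0$ and $\sV=\sM/\sM^1$. We use the same notation for subsets of letters, allowing any multipliers in $\kappa^{\alpha_t}\Gamma$.

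Cartan's Theorem B on $(\CC^*)^A$ gives $\E_\beta(z)=H^0(\sM(\hat A))^{S_A}$. The cluster argument of Lemma~\ref{local}, with $\vartheta$ in place of $\zeta$, shows that $\sV(\hat A)$ has finite support in the image of $\Sigma^A$. The map $\Sigma\to\EE$ is injective, so $H^0(\sV(\hat A))=\V(\hat A)$. It remains to show that $\sM^r(\hat A)/\sM^{r+1}(\hat A)$ has no cohomology for $r\ge1$.

Multiplication by $\Theta_{J,K}$, where $K=A\setminus J$, gives a surjection
\begin{equation}\label{gr}
\bigoplus_{|J|=r}\sM(J)\boxtimes\sV(\hat K)\longrightarrow\sM^r(\hat A)/\sM^{r+1}(\hat A).
\end{equation}
On the left the multipliers are changed by powers of $q$. We claim that \eqref{gr} is injective. The summand with index $J$ is supported on finitely many subvarieties $\EE^J\times\{\mathrm{pt}\}$, and it is torsion free over functions on $\EE^J$. So it suffices to check injectivity at a generic point of such a subvariety. The other summands vanish there, and every variable of $J$ is a cluster by itself. An order which begins with $r+1$ variables has a variable of $K$ among them. Therefore, near this point,
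\[
\sM^r(\hat A)=\mathcal O\boxtimes\sM(\hat K),\qquad \sM^{r+1}(\hat A)=\mathcal O\boxtimes\sM^1(\hat K),
\]
which proves the claim.

Choose $t\in J$, and take $t$ and the ratios $t'/t$ as coordinates on $\EE^J=\EE\times\EE^{r-1}$. The generators of $\sM(J)$ depend only on the ratios. So $\sM(J)$ is the external product of a line bundle of degree zero on $\EE$ and a coherent sheaf on $\EE^{r-1}$. The multiplier of this line bundle lies in $\kappa^{\beta_J}\Gamma$. By \eqref{nonres} the bundle is nontrivial and has no cohomology. The K\"unneth formula finishes the proof.
\end{proof}

Take $n=1$ and $z_1=1$. By Propositions~\ref{wf} and \ref{interp}, for each $\xi\in V[\beta]^*$ there is a unique function $W_V(\xi;A;\kappa)\in\E_\beta$ whose class in $\V(\hat A)$ is that of $\xi(w_V)$. All elements of $\E_\beta$ are obtained in this way. We call $W_V$ the \emph{elliptic weight function} of $V$.

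\subsection{Dynamical $R$-matrices}

Let $\pi$ be an order on $\{1,\dots,n\}$. Put $\epsilon_{kl}=1$ for $l\prec k$, $\epsilon_{kl}=-1$ for $l\succ k$, and $\epsilon_{kk}=0$. Denote by $\kappa q^\mu$ the character $\beta\mapsto\kappa^\beta q^{(\mu,\beta)}$. On a given block put
\[
\kappa_k=\kappa\, q^{\sum_l\epsilon_{kl}\mu_l}.
\]
These characters again satisfy \eqref{nonres}. For $\xi_k\in V_k[\beta_k]^*$ define
\begin{equation}\label{Wpi}
W_\pi(\xi_1\otimes\dots\otimes\xi_n)=\sum_{\substack{A=A_1\sqcup\dots\sqcup A_n\\ \beta_{A_k}=\beta_k}}\ \prod_kW_{V_k}(\xi_k;A_k/z_k;\kappa_k)\prod_{k\prec l}\Theta_{B_k,B_l}.
\end{equation}

The following observation will be used twice. Let $(A_k)$ and $(A'_k)$ be decompositions of $A$ such that
\begin{equation}\label{tri}
A'_k\cap A_l=\varnothing\qquad\text{whenever } k\prec l .
\end{equation}
Then $\bigcup_{l\preceq k}A'_l\subset\bigcup_{l\preceq k}A_l$ for all $k$. So the partial sums of the weights $\beta_{A'_l}$ do not exceed those of the $\beta_{A_l}$, and they all agree only if the decompositions coincide.

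\begin{proposition}\label{basis}
The map $W_\pi:V[\beta]^*\to\E_\beta(z)$ is an isomorphism.
\end{proposition}

\begin{proof}
Each term of \eqref{Wpi} is a combination of the $\Theta_\tau$, where $\tau$ lists the sets $B_k$ one after another in the order $\pi$. For $t\in A_k$ its multiplier is
\[
\kappa_k^{\alpha_t}q^{-(\lambda_k,\alpha_t)}\prod_{l\prec k}q^{(\beta_l-2\lambda_l,\alpha_t)}\prod_{l\succ k}q^{-(\beta_l,\alpha_t)}=\kappa^{\alpha_t}q^{-(\lambda,\alpha_t)} .
\]
So the image lies in $\E_\beta(z)$.

Identify $\V(\hat A)^{S_A}$ with $V[\beta]^*$ by \eqref{fact} and Proposition~\ref{wf}. Consider the class of the term $(A'_k)$ of \eqref{Wpi} in the summand $(A_k)$ of \eqref{fact}. If \eqref{tri} fails, then a variable of some $A_l$ precedes $z_l$ in all the orders $\tau$, and the class is zero. Hence $\ev\circ W_\pi$ is block triangular. A diagonal block is multiplication by $\prod_{k\prec l}\Theta_{B_k,B_l}$. This function is a unit at the points concerned and is invariant under $\prod S_{A_k}$. So the diagonal blocks are invertible.
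\end{proof}

We define the \emph{elliptic $R$-matrices} by
\begin{equation}\label{Rell}
\R_{\pi,\pi'}=W_\pi^{-1}W_{\pi'}=(\ev W_\pi)^{-1}(\ev W_{\pi'})\in\operatorname{End}V^* .
\end{equation}
The two factors on the right are block triangular matrices made of finitely many Taylor coefficients of theta functions. For $n=2$ we get an operator $\R_{12}(z_1/z_2;\kappa)$, which is meromorphic in $z_1/z_2$ by Cramer's rule.

Suppose that $\pi'$ differs from $\pi$ by exchanging neighbours $k\prec l$. Summing in \eqref{Wpi} first over the decompositions of $A_k\cup A_l$, we find
\begin{equation}\label{adj}
\R_{\pi,\pi'}=\R_{kl}\big(z_k/z_l;\ \kappa\, q^{\sum_{j\prec k}\mu_j-\sum_{j\succ l}\mu_j}\big).
\end{equation}
Hence $\R_{12}\R_{21}=1$. The two ways of reversing the order of three factors give the dynamical Yang--Baxter equation, in which we omit the arguments $z_k/z_l$:
\[
\R_{12}(\kappa q^{-\mu_3})\,\R_{13}(\kappa q^{\mu_2})\,\R_{23}(\kappa q^{-\mu_1})
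=\R_{23}(\kappa q^{\mu_1})\,\R_{13}(\kappa q^{-\mu_2})\,\R_{12}(\kappa q^{\mu_3}).
\]

On each block choose numbers $\nu_k$ and define an operator $z^{\nu_\pi}$ by
\[
p^{\nu_k}=\kappa_k^{\beta_k}\,q^{\sum_l\epsilon_{kl}(\lambda_k,\beta_l)},\qquad z^{\nu_\pi}=\prod_kz_k^{\nu_k}.
\]
Under $z_k\mapsto pz_k$ the function \eqref{Wpi} is multiplied by $\kappa_k^{-\beta_k}q^{(\lambda_k,\beta_k)}\prod_{l\succ k}q^{2(\lambda_k,\beta_l)}$. Therefore
\begin{equation}\label{zshift}
W_\pi z^{\nu_\pi}\big|_{z_k\mapsto pz_k}=q^{(\lambda_k,\beta)}\,W_\pi z^{\nu_\pi}.
\end{equation}

\begin{remark}\label{currents}
By \eqref{action}, the transposed modes of $E_i(t)$ act on the spaces $\V(\hat A)^{S_A}$ by right shuffle multiplication by $t^r\Lambda_i(t)$. Replace $\zeta$ by $\vartheta$ in this product, and $\Lambda_i$ by $\prod_k\vartheta(z_k,t)$. This gives an action of elliptic currents on the same spaces, and $1$ is a cyclic vector by Lemma~\ref{local}(ii). Each map $\ev W_\pi$ transfers the action to $V^*$. The operator $\R_{\pi,\pi'}$ is the unique intertwiner of two such actions which fixes the highest vector.
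\end{remark}

\section{Hypergeometric solutions and their monodromy}

\subsection{A regularized integral}

For general modules no torus separates the poles of our integrands. We define the integrals by analytic continuation; compare \cite[Section 10]{R}.

Put $t_0=1$, and consider a finite or countable set of arrows $e:a\to b$ between distinct elements of $\{0,\dots,m\}$. Attach to each arrow a monomial $x_e=c_et_a/t_b$, with $\sum|c_e|<\infty$. We call the product $D=\prod_e(1-x_e)$ \emph{admissible} if $\prod c_e\ne1$ along every simple oriented cycle. For $h$ holomorphic on $(\CC^*)^m$ and small $|\eta|$, put
\[
\mathcal J(\eta)=\int_{|t_1|=\dots=|t_m|=1}\frac{h}{\prod_e(1-\eta x_e)}\ \prod_{a=1}^m\frac{dt_a}{2\pi\mathrm i\,t_a}.
\]

\begin{lemma}\label{reg}
Let $D$ be admissible. Then $\mathcal J$ extends meromorphically to $|\eta|<2$ and is regular at $\eta=1$. The number $\oint_Dh/D:=\mathcal J(1)$ has the following properties.
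\begin{itemize}\itemsep=0pt
\item[\rm(a)] It is invariant under permutations and rescalings of the variables.
\item[\rm(b)] If $D'$ is a subproduct of $D$, then $\oint_Dh/D'=\oint_{D'}h/D'$.
\item[\rm(c)] If all $|x_e|<1$ on some torus, it is the ordinary integral over that torus.
\item[\rm(d)] If $\oint_Dgh/D=0$ for all Laurent polynomials $g$, then $h=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $M>2\max(1,\sup|c_e|)$, and let $\Omega$ be the set where all $|t_a/t_b|\le M^m$. Call an arrow \emph{large} if $|c_e|M^m\ge1/2$. There are finitely many large arrows. If some of them form a simple oriented cycle $e_1,\dots,e_l$, multiply the integrand by
\[
1=\frac1{1-\eta^lc_{e_1}\cdots c_{e_l}}\sum_{j=1}^l\eta^{j-1}x_{e_1}\cdots x_{e_{j-1}}(1-\eta x_{e_j}).
\]
Each resulting term has one large arrow fewer. By repeating this we reach a finite sum of terms whose large arrows contain no oriented cycle. The coefficients are rational in $\eta$ and regular at $\eta=1$.

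For such a term, order the vertices compatibly with its large arrows. Take the torus on which the absolute values of consecutive variables grow by the factor $M$. It lies in $\Omega$, and all remaining arrows satisfy $|x_e|<1/2$ on it. For small $\eta$ the contour can be moved to this torus. The integral is then holomorphic for $|\eta|<2$, which proves the first assertion.

Properties (a) and (c) follow by moving the torus for small $\eta$. For (b), a single factor can be cancelled because $1-x_e=(1-\eta x_e)+(\eta-1)x_e$ and all integrals are regular at $\eta=1$. So we may assume that no arrow of $D/D'$ is large. Then $\prod(1-x_e)/(1-\eta x_e)$, taken over $D/D'$, is not affected by the procedure above. It is holomorphic on $\Omega$ for $|\eta|<2$ and equals $1$ at $\eta=1$, which gives (b). For (d), take $g$ divisible by all factors with $|c_e|\ge1$, and apply (b) and (c) with the unit torus.
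\end{proof}

\subsection{The hypergeometric pairing}

Define the \emph{phase function}
\[
\Phi(A;z)=\prod_{x\ne y\in\hat A}\varphi(x,y)^{-1}.
\]
To describe the poles of the integrands, introduce the polynomials
\[
d_{t,t'}(u)=1-q^{-(\alpha_t,\alpha_{t'})}u,\quad d_{t,z_k}(u)=\prod_j(1-a_ju),\quad d_{z_k,t}(u)=\prod_j(1-u/b_j),\quad d_{z_k,z_l}=1,
\]
where $a_j,b_j$ belong to $\zeta(z_k,t)$ as in \eqref{ab}. For orders $\sigma,\tau$ on $\hat A$ put
\[
D^\tau=\prod_{x\prec_\tau y}\ \prod_{r\ge0}d_{x,y}(p^rx/y),\qquad
D_\sigma=D^\sigma\prod_{x\succ_\sigma y}\ \prod_{r\ge1}d_{x,y}(p^rx/y).
\]
A linear factor of $d_{x,y}(p^rx/y)$ is regarded as an arrow $x\to y$ of level $r$. All the letters $z_k$ are placed at the vertex $0$.

The product $D_\sigma$ is admissible, and hence so is $D^\sigma$. Indeed, if a simple cycle passes through $0$ using two different letters $z_k,z_l$, the product along it lies in $\Gamma p^\ZZ(z_k/z_l)^{\pm1}$. Otherwise it is a cycle of letters, and one of its arrows goes against $\sigma$. That arrow has positive level, so the product lies in $\Gamma p^r$ with $r\ge1$. In neither case is it equal to $1$.

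\begin{lemma}\label{pair}
Let $f=\sum f_\sigma Z_\sigma\in\M(\hat A)$, and let $W=\sum h_\tau\Theta_\tau$ with holomorphic $h_\tau$. The two sums in
\begin{equation}\label{pairing}
\<f,W\>_z:=\frac1{|S_A|}\sum_\sigma\oint_{D_\sigma}f_\sigma Z_\sigma\,W\,\Phi=\frac1{|S_A|}\sum_\tau\oint_{D^\tau}f\,h_\tau\Theta_\tau\,\Phi
\end{equation}
are defined and equal. Hence $\<f,W\>_z$ depends only on the functions $f$ and $W$.
\end{lemma}

\begin{proof}
Let $x\prec_\tau y$ and $u=x/y$. Up to constants, this pair contributes the following factors, where $c=q^{-(\alpha_t,\alpha_{t'})}$:
\[
\renewcommand{\arraystretch}{2.1}
\begin{array}{c|c|c|c}
(x,y)&\text{to }\Theta_\tau\Phi&\text{to $Z_\sigma$, if }x\prec_\sigma y&\text{to $Z_\sigma$, if }x\succ_\sigma y\\ \hline
(t,t')&(1-u)\dfrac{(pu/c)_\infty}{(cu)_\infty}&\dfrac{c-u}{1-u}&\dfrac{1-cu}{1-u}\\
(t,z_k)&\prod_j\dfrac{(b_ju)_\infty}{(a_ju)_\infty}&1&\prod_j\dfrac{1-a_ju}{1-b_ju}\\
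(z_k,t)&\prod_j\dfrac{(pu/a_j)_\infty}{(pu/b_j)_\infty}&\prod_j\dfrac{1-u/a_j}{1-u/b_j}&1
\end{array}
\]
So its contribution to $Z_\sigma\Theta_\tau\Phi$ has the denominator $\prod_rd_{x,y}(p^ru)$, with $r\ge0$ if $x\prec_\sigma y$ and $r\ge1$ otherwise. These factors are common to $D_\sigma$ and $D^\tau$. By Lemma~\ref{reg}(b), the integrals of $f_\sigma h_\tau Z_\sigma\Theta_\tau\Phi$ with respect to $D_\sigma$ and $D^\tau$ are equal. Now sum over $\sigma$ and $\tau$.
\end{proof}

The first expression in \eqref{pairing} is suited to shifts of the variables, and the second to asymptotics.

\begin{lemma}\label{cyc}
Let $\hat A=B\sqcup C$, $J=B\cap A$ and $\lambda_B=\sum_{z_k\in B}\lambda_k$. Let $z'$ be obtained from $z$ by multiplying all $z_k\in B$ by $p$. Let $f$ be a sum of products $gZ_{\sigma_B}Z_{\sigma_C}$, where $\sigma_B,\sigma_C$ are orders on $B,C$, and $g$ is a Laurent polynomial in the letters which is homogeneous of degree $d$ in $B$. Then for $W\in\E_\beta(z)$
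\[
\<fZ_{B,C},W\>_{z'}=p^d\,\kappa^{\beta_J}q^{-(\lambda_B,\beta)}\,\<fZ_{C,B},W\>_z .
\]
\end{lemma}

\begin{proof}
Let $\sigma=(\sigma_C,\sigma_B)$ and $\sigma'=(\sigma_B,\sigma_C)$ be the concatenated orders. In the integral on the left substitute $t\mapsto pt$ for $t\in J$, so that every letter of $B$ is multiplied by $p$. Then $D_{\sigma'}$ turns into $D_\sigma$, factor by factor.

Write $c(x,y)$ for the constant $c$ in \eqref{ab}. We have $\zeta(x,y)/\varphi(x,y)=c(x,y)/\varphi(x,py)$. So for $x\in C$ and $y\in B$,
\[
\frac{\zeta(py,x)}{\varphi(py,x)\varphi(x,py)}=\frac{c(y,x)}{c(x,y)}\cdot\frac{\zeta(x,y)}{\varphi(x,y)\varphi(y,x)} .
\]
The product of the constants on the right is $q^{(\lambda,\beta_J)-(\lambda_B,\beta)}$. The function $W$ is multiplied by $\kappa^{\beta_J}q^{-(\lambda,\beta_J)}$, and $f$ by $p^d$. The other factors do not change.
\end{proof}

Define $I_z:\E_\beta(z)\to V[\beta]$ by $I_z(W)=\<w,W\>_z$.

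\begin{proposition}\label{solve}
We have $I_{z^{(k)}}=q^{-(\lambda_k,\beta)}\,\mathsf K_k(z)\,I_z$.
\end{proposition}

\begin{proof}
Let $\pi$ and $\pi'$ be the standard order with $k$ moved to the last and to the first place. By \eqref{Rw}, the right group of $R$-matrices in $\mathsf K_k$ sends $w(A;z)$ to $w_\pi(A;z)$. The left group sends $w_{\pi'}(A;z^{(k)})$ to $w(A;z^{(k)})$. Apply Lemma~\ref{cyc} to each term of \eqref{wpi}, with $B=B_k$ and $d=0$. It gives $\<w_{\pi'},W\>_{z^{(k)}}=q^{-(\lambda_k,\beta)}\kappa^{\beta_k}\<w_\pi,W\>_z$.
\end{proof}

\subsection{Nondegeneracy for one module}

\begin{proposition}\label{nondeg}
Let $n=1$ and $z_1=1$. The map
\[
G_V(\kappa):V[\beta]^*\to V[\beta],\qquad \xi\mapsto\<w_V,W_V(\xi;A;\kappa)\>,
\]
is an isomorphism.
\end{proposition}

\begin{proof}
We first show that every $f\in\M(\hat A)$ is the sum of a reduced element and an element orthogonal to $\E_\beta$.

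Restore the letter $z_1$, so that $f$ is homogeneous of degree zero in $\hat A$. For $B\subset\hat A$, let $\deg_Bf$ be the order of growth of $f$ when the letters of $B$ are multiplied by $s\to\infty$. Choose positive numbers $\omega_t$, $t\in A$, with sum less than $1$, which together with $1$ are linearly independent over $\mathbb Q$. Put
\[
\omega_{z_1}=-\sum_{t\in A}\omega_t,\qquad \delta_B(f)=\deg_Bf+\sum_{x\in B}\omega_x,\qquad \delta(f)=\max_B\delta_B(f).
\]
Then $f$ is reduced if and only if $\delta(f)\le0$. The positive values of $\delta$ lie in a discrete set. So it suffices to decrease $\delta=\delta(f)>0$ by subtracting an element orthogonal to $\E_\beta$.

By the choice of the $\omega_t$, the maximum is attained at a unique set $B$, which is proper and nonempty. Let $C$ be its complement, and let $L$ be the leading coefficient of $f$ when $B$ is scaled. Expanding each $Z_\sigma$ in powers of $s^{-1}$ shows that $L$ is a sum of products $gZ_{\sigma_B}Z_{\sigma_C}$, with $g$ homogeneous both in $B$ and in $C$.

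We claim that $\delta_{B'}(L)<\delta$ for every $B'\ne B$. Write $f$ as a Laurent polynomial divided by a product of binomials $x-cy$. To obtain $L$, we keep some monomials of the numerator and replace each binomial which joins $B$ and $C$ by its monomial from $B$. For a set contained in $B$ or containing $B$, this does not change the degree of the denominator. So the degree of $L$ in such a set is at most that of $f$. Moreover, no binomial in the new denominator joins $B$ and $C$. Hence
\begin{align*}
\delta_{B'}(L)&\le\delta_{B'\cap B}(L)+\delta_{B'\cap C}(L)
=\delta_{B'\cap B}(L)+\delta_{B'\cup B}(L)-\delta\\
&\le\delta_{B'\cap B}(f)+\delta_{B'\cup B}(f)-\delta<\delta .
\end{align*}
The equality uses the homogeneity of $L$ in $B$. The last inequality holds because $B'\cap B$ or $B'\cup B$ differs from $B$.

Let $J$ be that one of $B,C$ which does not contain $z_1$, let $J'$ be the other, and let $d$ be the degree of $L$ in $J$. By Lemma~\ref{cyc}, the element
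\[
f_1=L\cdot\big(Z_{J,J'}-p^d\kappa^{\beta_J}Z_{J',J}\big)\in\M(\hat A)
\]
is orthogonal to $\E_\beta$. The bracket has degree at most zero in every set of letters. When $B$ is scaled, $Z_{J,J'}$ and $Z_{J',J}$ tend to elements of $\Gamma$. By \eqref{nonres} the bracket tends to a constant $c\ne0$. Thus $\delta(f-f_1/c)<\delta$, as required.

Now let $W\in\E_\beta$ and $\<w_V,W\>=0$. By Proposition~\ref{wf}, $W$ is orthogonal to all reduced symmetric elements. Since $W$ is symmetric, it is orthogonal to all reduced elements, and hence to $\M(\hat A)$. Lemma~\ref{reg}(d) gives $W=0$. So $G_V(\kappa)$ is injective, and therefore bijective.
\end{proof}

\subsection{Asymptotic solutions and connection matrices}

An order $\pi$ defines the asymptotic zone in which $|z_k|\ll|z_l|$ for $k\prec l$. Let $\rho=(\rho_1,\dots,\rho_{n-1})$ be the ratios $z_k/z_l$ for neighbours $k\prec l$. Define the block diagonal isomorphism $G_\pi:V^*\to V$ by
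\begin{equation}\label{G}
G_\pi=\prod_{k<l,\ k\prec l}q^{(\mu_k,\beta_l)}\prod_{k<l,\ k\succ l}q^{-(\lambda_k,\beta_l)}\cdot G_{V_1}(\kappa_1)\otimes\dots\otimes G_{V_n}(\kappa_n).
\end{equation}
It does not depend on $z$.

\begin{theorem}\label{main}
Let $\mathfrak g$ be any simple Lie algebra, and let $V_1,\dots,V_n$ be any irreducible $\Uq$-modules of category $\mathcal O$. Assume \eqref{nonres}, and fix $\beta\in Q_+$.
\begin{itemize}
\item[\rm(i)] For every generic $z$, the integral $I_z:\E_\beta(z)\to V[\beta]$ is an isomorphism. The solutions of \eqref{qkz} in $V[\beta]$ are exactly the functions $I_z(W(z))$, where $W(z)\in\E_\beta(z)$ and $W(z^{(k)})=q^{(\lambda_k,\beta)}W(z)$.
\item[\rm(ii)] For every order $\pi$, the function
\[
\Psi_\pi(z)=I_z\,W_\pi\,z^{\nu_\pi}\,G_\pi^{-1}\in\operatorname{End}V[\beta]
\]
extends to a meromorphic fundamental solution of \eqref{qkz}. It is the unique solution of the form $H(\rho)z^{\nu_\pi}$ such that $H$ is holomorphic at $\rho=0$ and the diagonal blocks of $H(0)$ are identity matrices.
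\item[\rm(iii)] The connection matrices are given by the elliptic $R$-matrices \eqref{Rell}, \eqref{adj}:
\[
\Psi_\pi^{-1}\,\Psi_{\pi'}=G_\pi\,z^{-\nu_\pi}\,\R_{\pi,\pi'}\,z^{\nu_{\pi'}}\,G_{\pi'}^{-1}.
\]
\end{itemize}
\end{theorem}

\begin{proof}
By Proposition~\ref{solve} and \eqref{zshift}, $\Psi_\pi$ satisfies \eqref{qkz} at generic points. We find its behaviour in the zone $\pi$.

Consider $I_zW_\pi(\xi_1\otimes\dots\otimes\xi_n)$. Since $w$ is symmetric, all terms of \eqref{Wpi} contribute equally. We keep one decomposition $(A_k)$ and replace $1/|S_A|$ by $\prod_k1/|S_{A_k}|$. Write
\[
W_{V_k}(\xi_k;A_k/z_k;\kappa_k)=\sum_{\tau_k}h_{\tau_k}(A_k/z_k)\,\Theta_{\tau_k},
\]
where $\tau_k$ runs over the orders on $B_k$. The chosen term is the sum of the products $\prod_kh_{\tau_k}\cdot\Theta_\tau$, where $\tau$ is the concatenation of the $\tau_k$ in the order $\pi$.

We use the second expression in \eqref{pairing}. For each $\tau_k$ fix a torus in the variables $A_k/z_k$ on which $|x|\ll|y|$ whenever $x\prec y$ in $B_k$. For small $\rho$, Lemma~\ref{reg}(c) turns $\oint_{D^\tau}$ into the ordinary integral over the product of these fixed tori. On this product, $\Theta_\tau\Phi$ consists of the corresponding functions for the separate $B_k$ and of the factors which join different $B_k$. By the table in Lemma~\ref{pair}, the latter are holomorphic in $\rho$ and equal $1$ at $\rho=0$.

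Next consider the term of $w$ with decomposition $(A'_k)$. Its factors $\zeta(x,y)$ are holomorphic in $\rho$ on the contour. The factor $w_{V_k}(A'_k/z_k)$ is a Laurent polynomial in $\rho$ divided by a polynomial which does not vanish there at $\rho=0$. Letting one $\rho_j$ tend to zero sends a subset of its arguments to zero or to infinity. Since $w_{V_k}$ is reduced, no negative power of $\rho_j$ occurs. So this factor is also holomorphic at $\rho=0$.

If $A'_k$ meets $A_l$ for some $l\succ k$, then one of these limits sends a nonempty subset of the arguments to infinity. By \eqref{red} the factor vanishes at $\rho=0$. Hence only the decompositions satisfying \eqref{tri} survive, and the value of $I_zW_\pi$ at $\rho=0$ is block triangular.

Its diagonal blocks come from $A'_k=A_k$. For $k<l$, the factor $Z_{B_k,B_l}$ of $w$ tends to $q^{(\mu_k,\beta_l)}$ if $k\prec l$, and to $q^{-(\lambda_k,\beta_l)}$ if $k\succ l$. The remaining integral splits into the integrals $G_{V_k}(\kappa_k)\xi_k$. So the diagonal part is $G_\pi$, and $\Psi_\pi=H(\rho)z^{\nu_\pi}$ with $H$ as in (ii). The matrix $H(0)$ is unitriangular.

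In particular, $I_z$ is invertible for generic $z$ deep in the zone. Any point is brought there by shifts $z_k\mapsto p^{\pm1}z_k$. The operators $\mathsf K_k$ are rational, and they are regular and invertible at generic points. So $\Psi_\pi$ extends meromorphically, and $I_z$ is invertible at every generic point. With Proposition~\ref{solve} this proves (i).

For uniqueness in (ii), let $H'(\rho)z^{\nu_\pi}$ be another such solution. Then $z^{-\nu_\pi}H^{-1}H'z^{\nu_\pi}$ is invariant under all the shifts. So the block of $H^{-1}H'$ with indices $(\beta_k),(\beta'_k)$ is a power series in $\rho$ which is multiplied by an element of $\kappa^{\beta_k-\beta'_k}\Gamma$ under $z_k\mapsto pz_k$. By \eqref{nonres}, the off-diagonal blocks vanish. The diagonal blocks are invariant power series, hence constants. Comparing diagonal blocks at $\rho=0$ gives $H'=H$.

Finally, (iii) follows from the definition of $\Psi_\pi$ by cancelling $I_z$.
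\end{proof}

\subsection{The vector representation of $U_q(\widehat{\mathfrak{sl}}_2)$}

We show how the construction works in the simplest case, which is contained in \cite{TV2}. Let $\alpha$ be the simple root, write $\kappa$ for $\kappa^\alpha$, and take $\Lambda(t)=q^{-1}(1-q^2t)/(1-t)$ and $\beta=\alpha$. The module $\M^1$ consists of Laurent polynomials, and elements of $\M$ may have a simple pole at $t=1$. So $\ev$ takes the residue at this point. In the basis $F[0]v$ we have
\[
w_V=\frac1{t-1},\qquad W_V=\phi_{\kappa/q}(t),\qquad \phi_\chi(t)=-\frac{(p)_\infty^2\,\theta(t/\chi)}{\theta(1/\chi)\,\theta(t)},\qquad \Phi=\frac{(t)_\infty}{(q^2t)_\infty}.
\]
The $q$-binomial theorem and the triple product identity give
\[
G_V(\kappa)=-\frac{(p)_\infty(q\kappa)_\infty}{(q^2)_\infty(\kappa/q)_\infty}.
\]
Now let $n=2$ and $u=z_1/z_2$. Put
\[
b(u)=\frac{\theta(q^2u)}{\theta(u)},\qquad c(u)=\frac{\theta(q^2)\theta(u/\kappa)}{\theta(1/\kappa)\theta(u)}.
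\]
For the standard order, the functions \eqref{Wpi} are $\phi_{\kappa/q^2}(t/z_1)$ and $b(t/z_1)\phi_\kappa(t/z_2)$. For the opposite order, $z_1$ and $z_2$ are exchanged. Taking residues at $t=z_1$ and $t=z_2$, we get
\[
\R_{12}(u;\kappa)=\begin{pmatrix}1&c(u)\\0&b(1/u)\end{pmatrix}^{-1}\begin{pmatrix}b(u)&0\\c(1/u)&1\end{pmatrix}.
\]
Up to a gauge transformation, this is the nontrivial block of Felder's $R$-matrix \cite{F}.

\appendix

\section{Current realization of $\Uq$}

We follow \cite{EKhP,KP1}, with zero central charge and no grading operator. Put $q_i=q^{(\alpha_i,\alpha_i)/2}$. The algebra is generated by the modes of
\begin{gather*}
E_i(z)=\sum_{r\in\ZZ}E_i[r]z^{-r},\qquad F_i(z)=\sum_{r\in\ZZ}F_i[r]z^{-r},\\
\psi_i^\pm(z)=k_i^{\pm1}\exp\Big(\pm(q_i-q_i^{-1})\sum_{r>0}h_i[\pm r]z^{\mp r}\Big).
\end{gather*}
The index of a mode is its loop degree. The Cartan currents $\psi_i^\pm$ commute with each other. With $c=q^{-(\alpha_i,\alpha_j)}$ and $\delta(z)=\sum_{r\in\ZZ}z^r$ we have
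\begin{gather}
(z-cw)F_i(z)F_j(w)=(cz-w)F_j(w)F_i(z),\nonumber\\
\psi_i^\pm(z)F_j(w)\psi_i^\pm(z)^{-1}=\frac{cz-w}{z-cw}\,F_j(w),\label{psiF}\\
[E_i(z),F_j(w)]=\delta_{ij}\,\delta(z/w)\,\frac{\psi_i^+(w)-\psi_i^-(w)}{q_i-q_i^{-1}}.\label{EF}
\end{gather}
The fraction in \eqref{psiF} is expanded in powers of $z^{\mp1}$. The first two relations also hold for the currents $E_i$, with $c^{-1}$ in place of $c$. There are in addition the Serre relations, which we do not use explicitly.

The standard Borel subalgebras $U_q(\mathfrak b^\pm)$ are generated by the $k_i^{\pm1}$ and the affine Chevalley generators $e_{\pm\alpha_i}$. Here $e_{\alpha_i}=E_i[0]$ and $e_{-\alpha_i}=F_i[0]$ for $i\ne0$, and $e_{\pm\alpha_0}$ has loop degree $\pm1$. The subalgebra $U_q(\mathfrak n^-)$ is generated by the $e_{-\alpha_i}$ alone. Tensor products are formed with the coproduct
\[
e_{\alpha_i}\mapsto1\otimes e_{\alpha_i}+e_{\alpha_i}\otimes k_i,\qquad
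e_{-\alpha_i}\mapsto e_{-\alpha_i}\otimes1+k_i^{-1}\otimes e_{-\alpha_i},\qquad k_i\mapsto k_i\otimes k_i .
\]
It is opposite to the one in \cite{EKhP,KP1}. This only reverses the numbering of the factors, and \eqref{copr} is written accordingly.

Let $U_F$ be generated by the $F_i[r]$, the $k_i^{\pm1}$, and the $h_i[r]$ with $r>0$. Put
\[
U_f^-=U_F\cap U_q(\mathfrak n^-),\qquad U_F^+=U_F\cap U_q(\mathfrak b^+).
\]
Thus $F_i[r]\in U_F^+$ for $r>0$. The zero modes lie in $U_f^-$, unlike in \cite{KP2}. By \cite{EKhP}, multiplication $U_f^-\otimes U_F^+\to U_F$ is a linear isomorphism. The projections are
\[
P^+(f_-f_+)=\varepsilon(f_-)f_+,\qquad P^-(f_-f_+)=f_-\varepsilon(f_+),\qquad f_-\in U_f^-,\ f_+\in U_F^+,
\]
where $\varepsilon$ is the counit. The Drinfeld coproduct is given by $\Delta^{(D)}F_i(z)=1\otimes F_i(z)+F_i(z)\otimes\psi_i^+(z)$, with $\psi_i^+(z)$ group-like. The ordered decomposition of \cite{EKhP} states that
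\begin{equation}\label{dec}
f=\sum P^-(f'')\,P^+(f')\qquad\text{if}\qquad\Delta^{(D)}f=\sum f'\otimes f'' .
\end{equation}

\end{document}
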